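\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcounter{claimno}
\newcommand{\sta}[1]{\par\medskip\refstepcounter{claimno}\noindent(\theclaimno) \emph{#1}\par\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}

\title{Walls, subdivided stars and bounded tree independence number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a forest whose components are subdivided stars. We show that the tree independence number is at most a constant $c(F,t)$ for graphs with no induced subgraph isomorphic to $F$, to $K_{t,t}$, to a subdivision of the $t\times t$-wall, or to the line graph of such a subdivision. No other graph $F$ has this property for all $t$. When $F$ is a subdivided claw, Chudnovsky, Codsi, Lokshtanov, Milani\v{c} and Sivashankar obtained the bound $O(\log^4 n)$, and Hajebi and Spirkl later obtained a constant bound when every component of $F$ has at most three leaves. When $F$ is a star, our theorem proves the conjecture of Dallard, Krnc, Kwon, Milani\v{c}, Munaro, \v{S}torgel and Wiederrecht that $K_{1,d}$-free graphs excluding a planar induced minor have bounded tree independence number.

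The main step is an induced version of Menger's theorem: a $K_{1,d}$-free graph has either $k$ pairwise anticomplete $A$--$B$ paths, or an $A$--$B$ separator contained in the neighborhood of $O_{d,\eps}(k^{1+\eps})$ vertices.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Graphs are finite, and have no loops or parallel edges unless we say otherwise. We identify a set of vertices with the subgraph it induces. A graph \emph{contains} $H$ if it has an induced subgraph isomorphic to $H$. Otherwise it is \emph{$H$-free}, and it is \emph{$\mathcal H$-free} if it contains no member of the family $\mathcal H$. An \emph{induced minor} is obtained by deleting vertices and contracting edges.

For $X\subseteq V(G)$, the set $N[X]$ consists of $X$ and all vertices with a neighbor in $X$, and $N(X)=N[X]\sm X$. If $X\subseteq N[Y]$, then $Y$ is a \emph{core} of $X$. Two sets $X,Y$ \emph{touch} if $X\cap N[Y]\neq\emptyset$, and are \emph{anticomplete} otherwise. A \emph{path} in a graph is always an induced path. An \emph{$A$--$B$ path} has one end in $A$ and the other in $B$, and may consist of one vertex. An \emph{$A$--$B$ separator} is a set that meets all $A$--$B$ paths. Every connected set meeting both $A$ and $B$ includes an $A$--$B$ path, so Menger's theorem is valid with these conventions.

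A \emph{tree decomposition} of $G$ assigns a \emph{bag} $\chi(x)\subseteq V(G)$ to each node $x$ of a tree, so that the nodes whose bags contain any given vertex form a non-empty subtree, and the two ends of each edge share a bag. The \emph{treewidth} of $G$ is less than $h$ if this can be done with bags of size at most $h$. Write $\alpha(X)$ for the largest size of a stable subset of $X$. The \emph{tree independence number} of $G$ is the least $c$ for which some tree decomposition satisfies $\alpha(\chi(x))\le c$ for all $x$. The parameter is due to Yolov~\cite{Yolov} and to Dallard, Milani\v{c} and \v{S}torgel~\cite{DMS}. In classes where it is bounded, \textsc{Maximum Weight Independent Set} can be solved in polynomial time~\cite{DFGKM,DMS,Yolov}.

Let $\cW_t$ be the family of subdivisions of the $t\times t$-wall (the hexagonal grid), and let $\cL_t$ be the family of their line graphs. For large $t$, these graphs and $K_{t,t}$ have large tree independence number. Excluding all of them does not bound the parameter, so one asks what else should be excluded. Let $S_{t,t,t}$ be the result of replacing each edge of $K_{1,3}$ by a path with $t$ edges. Our starting point is a theorem of Chudnovsky, Codsi, Lokshtanov, Milani\v{c} and Sivashankar.

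\begin{theorem}[\cite{TI5}]\label{thm:TI5}
For fixed $t$, the $\cL_t\cup\{S_{t,t,t},K_{t,t}\}$-free graphs on $n$ vertices have tree independence number $O(\log^4 n)$.
\end{theorem}

Hajebi and Spirkl removed the dependence on $n$, and allowed several claws.

\begin{theorem}[\cite{HS}]\label{thm:HS}
Let $F$ be a forest in which each component has at most three leaves. For fixed $t$, the $\cL_t\cup\{F,K_{t,t}\}$-free graphs have bounded tree independence number.
\end{theorem}

In both theorems the excluded forest is contained in every large subdivided wall. Less is known once the forest has a vertex of degree four. Already for stars this is the subject of a conjecture of Dallard, Krnc, Kwon, Milani\v{c}, Munaro, \v{S}torgel and Wiederrecht.

\begin{conjecture}[\cite{DKKMMSW}]\label{conj:star}
For every $d$ and every planar graph $H$, the $K_{1,d}$-free graphs with no induced minor isomorphic to $H$ have bounded tree independence number.
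\end{conjecture}

Korhonen~\cite{Korhonen} proved the corresponding statement for graphs of bounded degree. The conjecture is known when $H$ is a wheel~\cite{CHMW} or a forest~\cite{HJ}; see \cite{BCKV,DKKMMSW} for other cases. For general $H$, the best bound we are aware of is polylogarithmic in $n$, and is due to Chudnovsky, Czy\.zewska, Pilipczuk and Rz\k{a}\.zewski~\cite{TI7}.

Let $\Sigma_t$ be the result of replacing each edge of $K_{1,t}$ by a path with $t$ edges, and let $F_t$ be the disjoint union of $t$ copies of $\Sigma_t$. A \emph{subdivided star forest} is a graph contained in $F_t$ for some $t$. Here is our main theorem.

\begin{theorem}\label{thm:main}
For each positive integer $t$ there is a constant $c(t)$ that bounds the tree independence number of all $\cW_t\cup\cL_t\cup\{F_t,K_{t,t}\}$-free graphs.
\end{theorem}

A forest $F$ as in Theorem~\ref{thm:HS} is contained in $F_t$ and in every member of $\cW_t$ when $t$ is large. So Theorem~\ref{thm:main} includes Theorems~\ref{thm:TI5} and~\ref{thm:HS}. Moreover, for large $t$ both $F_t$ and $K_{t,t}$ contain $K_{1,d}$, and it is well known that a given planar graph is an induced minor of every member of $\cW_t\cup\cL_t$. We deduce:

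\begin{corollary}
Conjecture~\ref{conj:star} is true.
\end{corollary}

Theorem~\ref{thm:main} is the tree independence analogue of a result of Abrishami, Alecu, Chudnovsky, Hajebi and Spirkl, which we will use.

\begin{theorem}[\cite{TW7}]\label{thm:clean}
A graph $F$ is a subdivided star forest if and only if, for every $t$, the $\cW_t\cup\cL_t\cup\{F,K_t,K_{t,t}\}$-free graphs have bounded treewidth.
\end{theorem}

By Ramsey's theorem, $K_t$-free graphs of bounded tree independence number have bounded treewidth. Therefore the excluded forest in Theorem~\ref{thm:main} is as general as possible.

\begin{corollary}
A graph $F$ is a subdivided star forest if and only if, for every $t$, the $\cW_t\cup\cL_t\cup\{F,K_{t,t}\}$-free graphs have bounded tree independence number.
\end{corollary}

Most of the work goes into the following induced Menger theorem, in which no wall is excluded. For graphs of bounded degree such a theorem, with a linear bound, was proved by Gartland, Korhonen and Lokshtanov~\cite{GKL} and by Hendrey, Norin, Steiner and Turcotte~\cite{HNST}.

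\begin{theorem}\label{thm:menger}
For every integer $d\ge2$ and every $\eps>0$ there is $c=c(d,\eps)$ as follows. Let $G$ be $K_{1,d}$-free, let $A,B\subseteq V(G)$, and let $k$ be a positive integer. Then $G$ has either $k$ pairwise anticomplete $A$--$B$ paths, or an $A$--$B$ separator with a core of size at most $ck^{1+\eps}$.
\end{theorem}

\subsection{Outline of the proof}

Sections~\ref{sec:linkages}--\ref{sec:degree} are devoted to Theorem~\ref{thm:menger}. Suppose that no $A$--$B$ separator has a small core. In Section~\ref{sec:linkages} we use linear programming duality to find, after replacing vertices by cliques, a graph with $M$ disjoint $A$--$B$ paths whose maximum degree is a small fraction of $M$. We have no control over $M$ at this point. The goal is to bring the degree down to a constant while keeping the ratio large.

In Section~\ref{sec:halving} we divide the number of paths by two and the degree by almost two. The errors are summable, so the step can be repeated any number of times. This is why our bounds do not depend on $|V(G)|$. Keeping a random half of the paths does not work, because a path may visit arbitrarily many neighborhoods. Instead we let the new paths switch occasionally from one old path to another, in such a way that each neighborhood is affected by few random choices and the Local Lemma applies. We end with $M$ paths and degree $O(M^{0.9})$. In Section~\ref{sec:degree} we can afford larger losses, and we reach bounded degree by iterated rounding and contraction.

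In Section~\ref{sec:stars} we extend the Menger theorem to $\{F_t,K_{t,t}\}$-free graphs, by applying Theorem~\ref{thm:menger} to an auxiliary graph whose vertices are connected subsets of $G$. In Section~\ref{sec:final} we use this to show that large tree independence number forces a $4$-colorable induced subgraph of large treewidth, which Theorem~\ref{thm:clean} rules out.

\section{Linkages in graphs with no induced star}\label{sec:linkages}

Throughout Sections~\ref{sec:linkages}--\ref{sec:degree}, $d\ge 2$ is fixed and $G$ is a $K_{1,d}$-free graph with two distinguished sets $A,B$. Let $\kappa(G)$ be the maximum number of disjoint $A$--$B$ paths, and let $\Lambda(G)=\max_v|N[v]|$.

A \emph{blow-up} of $G$ is obtained by replacing each vertex by a possibly empty clique, where two cliques are completely joined if the original vertices are adjacent, and are anticomplete otherwise. The sets $A$ and $B$ are replaced by the unions of their cliques. Induced subgraphs are blow-ups, a blow-up of a blow-up is a blow-up, and all blow-ups of $G$ are $K_{1,d}$-free. If a blow-up has $k$ pairwise anticomplete $A$--$B$ paths, then so does $G$. For a multiset $\cP$ of paths, the \emph{load} at a vertex $v$ is
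\[\ell_\cP(v)=\sum_{P\in\cP}|P\cap N[v]|.\]

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}[(a)]
\item A $q$-colorable subset of $N[v]$ has at most $dq$ vertices. In particular, a path has at most $2d$ vertices in $N[v]$.
\item Among any $q^d$ vertices of $N[v]$, with repetitions allowed, some $q$ are pairwise equal or adjacent.
\item If a multiset of at least $M$ $A$--$B$ paths has load at most $L$ at every vertex, then $G$ has a blow-up $G'$ with $\kappa(G')\ge M$ and $\Lambda(G')\le L$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\alpha(N[v])<d$, which gives (a), and gives (b) by the Erd\H{o}s--Szekeres bound on Ramsey numbers. For (c), replace each vertex by a clique with one vertex for each path through it.
\end{proof}

The next lemma provides the first linkage. Linear programming was applied to separators of small stability number in~\cite{CEL}, with losses depending on $|V(G)|$. Here the loss depends only on $d$.

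\begin{lemma}\label{lem:lp}
Let $k>0$, and assume that no $A$--$B$ separator of $G$ has a core of size at most $3dk$. Then for every sufficiently large $M$ there is a blow-up $G'$ of $G$ with $\kappa(G')\ge M$ and $\Lambda(G')\le M/k$.
\end{lemma}
\begin{proof}
Choose weights $x_P\ge0$ on the $A$--$B$ paths to maximize $\nu=\sum_P x_P$, subject to $\sum_Px_P|P\cap N[v]|\le1$ for all $v$. By duality there are $y_v\ge0$ with $\sum_vy_v=\nu$ such that, writing $z(u)=\sum_{v\in N[u]}y_v$, every $A$--$B$ path $P$ satisfies $\sum_{u\in P}z(u)\ge1$.

Build a maximal stable set $I$ greedily, examining the vertices in non-increasing order of $z$. Then $V(G)$ has a partition $(V_i:i\in I)$ with $i\in V_i\subseteq N[i]$ and $z(u)\le z(i)$ for all $u\in V_i$. By Lemma~\ref{lem:basic}(a), $\sum_{i\in I}z(i)\le d\nu$.

Contract each $V_i$ to a vertex, and consider a path in the resulting graph from a part meeting $A$ to a part meeting $B$. It gives rise to an $A$--$B$ path of $G$ that uses only its parts, and at most three vertices from each. Hence the sum of $z(i)$ over its parts is at least $1/3$, and there are at most $3d\nu$ disjoint such paths. By Menger's theorem, the union of at most $3d\nu$ parts is an $A$--$B$ separator of $G$. It follows that $\nu>k$.

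Take $\lceil Mx_P/\nu\rceil$ copies of each path $P$. This gives at least $M$ paths, with all loads at most $M/\nu+O(1)$ as $M\to\infty$. The result follows from Lemma~\ref{lem:basic}(c).
\end{proof}

We use a theorem of Ding and Oporowski; see \cite{Wood} for a proof with a better constant.

\begin{theorem}[\cite{DO}]\label{thm:tp}
Let $h,\Delta$ be positive integers, and let $J$ be a graph of treewidth less than $h$ and maximum degree at most $\Delta$. Then $V(J)$ can be partitioned into sets of size at most $24h\Delta$, indexed by the nodes of a tree, so that the ends of every edge lie in the same part or in parts indexed by adjacent nodes.
\end{theorem}

\begin{corollary}\label{cor:levels}
The vertices of such a graph $J$ can be given integer \emph{levels} so that the levels of adjacent vertices differ by at most one, and for every $j\ge1$, a connected set that lies within $j$ consecutive levels has at most $(25h\Delta^2)^j$ vertices.
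\end{corollary}
\begin{proof}
Root the tree, and let the level of a vertex be the depth of its part. Each part has neighbors in at most $24h\Delta^2$ other parts. The parts met by a connected set form a subtree, so if the set lies within $j$ consecutive levels then it meets at most $(1+24h\Delta^2)^{j-1}$ parts.
\end{proof}

For a positive integer $M$, call $G$ \emph{$M$-minimal} if $\kappa(G)\ge M$ and $\kappa(G\sm v)<M$ for all $v\in V(G)$. The treewidth bound below is a standard uncrossing argument, and the partition is obtained as in~\cite{ADOV}.

\begin{lemma}\label{lem:minimal}
Let $G$ be $M$-minimal. Then $V(G)$ is the union of $M$ disjoint $A$--$B$ paths, $\Lambda(G)\le 2dM$, and $G$ has treewidth less than $2M$. Moreover, $V(G)$ has a partition $(U_0,U_1)$ such that all components of $U_0$ and of $U_1$ have at most $200d^2M^3$ vertices.
\end{lemma}
\begin{proof}
Take $M$ disjoint $A$--$B$ paths. By minimality they cover $V(G)$, and each has just one vertex in $A$ and one in $B$. Thus $|A|=|B|=M$, and $\Lambda(G)\le2dM$ by Lemma~\ref{lem:basic}(a).

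Consider pairs $(U,W)$ with $U\cup W=V(G)$, $A\subseteq U$, $B\subseteq W$, and $U\sm W$ anticomplete to $W\sm U$. Always $|U\cap W|\ge M$; call the pair \emph{tight} if equality holds. By submodularity, if $(U,W)$ and $(U',W')$ are tight, then so are $(U\cap U',W\cup W')$ and $(U\cup U',W\cap W')$. By Menger's theorem in $G\sm v$, every vertex $v$ belongs to $U\cap W$ for some tight pair.

Take a maximal chain of tight pairs $(A_0,B_0),\dots,(A_r,B_r)$, with the $A_i$ increasing and the $B_i$ decreasing. It starts with $(A,V(G))$ and ends with $(V(G),B)$. Write $X_i=A_i\cap B_i$. Suppose that $v$ is in no $X_i$. Then $v\in B_i\sm A_i$ and $v\in A_{i+1}\sm B_{i+1}$ for some $i$. If $(U,W)$ is tight and $v\in U\cap W$, then
\[\bigl((U\cup A_i)\cap A_{i+1},\ (W\cap B_i)\cup B_{i+1}\bigr)\]
is a tight pair with $v$ on both sides, and it can be inserted into the chain, a contradiction. Hence for each $v$ the indices $i$ with $v\in X_i$ form a non-empty interval. No index lies strictly between the intervals of two adjacent vertices. So the sets $X_i\cup X_{i+1}$, where $X_{r+1}=\emptyset$, are the bags of a tree decomposition.

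Finally, apply Corollary~\ref{cor:levels} with $h=2M$ and $\Delta=2dM$, and divide the vertices according to the parity of their levels.
\end{proof}

\section{Halving a linkage}\label{sec:halving}

The proof in this section draws on three known techniques: repeated halving with the Local Lemma, as in~\cite{Alon}; sparsification by independent choices on the cycles of a cycle decomposition, as in~\cite{CGPSSW}; and the shifting method of Baker~\cite{Baker}. We cannot make our cycles short, and the next lemma is the substitute. In a multigraph, cycles need not be induced and may have length two.

\begin{lemma}\label{lem:cycles}
Let $H$ be a loopless multigraph of treewidth less than $h$ in which all degrees are even. Then $E(H)$ can be partitioned into cycles $C_1,\dots,C_z$ such that each $C_j$ has at most $3h$ vertices that lie on later cycles.
\end{lemma}
\begin{proof}
Delete the isolated vertices, and call a vertex \emph{big} if its degree is at least four. By induction on $|E(H)|$, it suffices to find one cycle with at most $3h$ big vertices. We may assume that $H$ has at least $h$ big vertices.

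Take a rooted tree decomposition with bags of size at most $h$, in which every node has at most two children. For a node $x$, let $X_x$ be the set of vertices that appear only in the bags of $x$ and its descendants. Choose $x$ as far from the root as possible such that $X_x$ has at least $h$ big vertices. Every vertex of $X_x\sm\chi(x)$ is in $X_y$ for a child $y$ of $x$, so $X_x\cup\chi(x)$ has at most $3h$ big vertices. By summing degrees, at least $|X_x|+h$ edges have an end in $X_x$. All these edges have both ends in $X_x\cup\chi(x)$, a set of at most $|X_x|+h$ vertices. Hence they include a cycle.
\end{proof}

We use three standard probabilistic facts (see~\cite{MU}).
\begin{itemize}
\item \emph{Hoeffding's inequality.} A sum of $g$ independent random variables with values in $[0,b]$ exceeds its mean by $x$ or more with probability at most $\exp(-2x^2/(gb^2))$.
\item \emph{Chernoff's bound.} A binomial random variable with mean at most $r/6$ is at least $r$ with probability at most $2^{-r}$.
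\item \emph{The Local Lemma.} If each of finitely many events has probability at most $p$ and is mutually independent of all but at most $D$ of the others, and $ep(D+1)\le1$, then with positive probability none of them occurs.
\end{itemize}

\begin{theorem}\label{thm:halving}
There is $M_0=M_0(d)$ as follows. If $M\ge M_0$ is a power of two and $\kappa(G)\ge M$, then $G$ has a blow-up $G'$ with
\[\kappa(G')\ge M/2\qquad\text{and}\qquad\Lambda(G')\le\Lambda(G)/2+2M^{0.9}.\]
\end{theorem}
\begin{proof}
We may assume that $G$ is $M$-minimal, and we take $M$ large throughout. Let $U_0,U_1$ be as in Lemma~\ref{lem:minimal}. Put
\[s=200d^2M^3,\qquad h=2M+2,\qquad R=\lceil M^{0.2}\rceil,\]
and let $m$ be the power of two with $\sqrt M\le m<2\sqrt M$. Take $M$ disjoint $A$--$B$ paths, directed from $A$ to $B$, and divide them into $g=M/m$ \emph{groups} of $m$ paths. Each group will be replaced by $m/2$ random paths, independently of the other groups. Until the last part of the proof we work with one group $\cP$.

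Let $V_\cP$ be the union of the paths in $\cP$. A \emph{cell} is a component of $V_\cP\cap U_0$ or of $V_\cP\cap U_1$. Cells have at most $s$ vertices. Distinct cells in the same set $U_i$ are anticomplete, and so:

\sta{For every $v\in V(G)$, at most $2d$ cells meet $N[v]$.\label{fewcells}}

A \emph{run} is a maximal subpath of a member of $\cP$ that lies in one cell. Define a directed multigraph $H$ whose nodes are the cells and two new nodes $\sigma,\tau$. Each path of $\cP$ contributes an arc from $\sigma$ to the cell of its first run, an arc from the cell of each run to the cell of the next run, and an arc from the cell of its last run to $\tau$. Thus each run in a cell $x$ has two arcs, one entering $x$ and one leaving $x$, and these pairs partition the arcs at $x$.

The underlying multigraph of $H$ is loopless, and its degrees are even and at most $2s$. Since cells are disjoint and connected, it has treewidth less than $h$. Let $C_1,\dots,C_z$ be as in Lemma~\ref{lem:cycles}, ignoring directions. For a cell $x$, the two arcs at $x$ of the last cycle through $x$ are \emph{special at $x$}.

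Let $\Gamma$ be the bipartite graph whose vertices are the cells and the cycles $C_1,\dots,C_z$, where a cell $x$ is adjacent to every cycle through $x$ except the last one. Its maximum degree is at most $\max(s,3h)=s$. Take a tree decomposition of $H$ with bags of size at most $h$, add to each bag all the cycles $C_j$ through its members, and remove $\sigma,\tau$. Since each cycle is connected in $H$, this is a tree decomposition of $\Gamma$, with bags of size at most $h(s+1)$. Apply Corollary~\ref{cor:levels} to $\Gamma$. As $25h(s+1)s^2\le M^{11}$, we obtain levels with the following property.

\sta{A connected subset of $\Gamma$ that lies within $j$ consecutive levels has at most $M^{11j}$ vertices.\label{growth}}

Divide the integers into intervals of $R+1$ levels, called \emph{bands}. For every band, and every component $K$ of the subgraph of $\Gamma$ induced by the vertices in that band, choose $\rho_K$ independently and uniformly among the first $R$ levels of the band. \emph{Mark} the cells of $K$ at levels $\rho_K$ and $\rho_K+1$. Each cell is marked with probability at most $2/R$. A \emph{cluster} is a component of the graph obtained from $\Gamma$ by deleting the marked cells.

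\sta{Every cluster lies within two consecutive bands.\label{twobands}}

Otherwise the cluster includes a path of $\Gamma$ that stays in one band and joins its first level to its last. This path lies in a single component $K$, and has an edge between levels $\rho_K$ and $\rho_K+1$. One end of that edge is a cell, and this cell is marked, a contradiction. Hence \eqref{twobands} holds.

\medskip
A run in a cell $x$ is \emph{intact} if $x$ is unmarked and neither arc of the run is special at $x$. An unmarked cell has at most two runs that are not intact. We now pair up the arcs at each node of $H$.
\begin{itemize}
\item At $\sigma$, at $\tau$ and at each marked cell, two arcs are paired if they belong to the same cycle $C_j$.
\item At an unmarked cell, we pair the two special arcs, and we pair the two arcs of each intact run. Either no arcs or two arcs remain, and in the second case we pair them.
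\end{itemize}
The pairs link the arcs into closed trails of the underlying multigraph. Fix in advance a linear order of the arcs, and toss an independent fair coin for every arc. Traverse each closed trail so that its least arc is traversed forwards if and only if the coin of that arc shows heads. An arc is \emph{kept} if it is traversed forwards. Given the marks, each arc is kept with probability $1/2$.

\sta{Exactly $m/2$ kept arcs leave $\sigma$, and at each cell equally many kept arcs enter and leave. If one arc of an intact run is kept, then so is the other.\label{balance}}

Suppose that a node has $i$ entering arcs and $o$ leaving arcs, of which $i'$ and $o'$ are kept. The trails arrive at the node as often as they depart, so $i'+(o-o')=o'+(i-i')$. That is, $o'-i'=(o-i)/2$, which gives the first sentence. The two arcs of an intact run are consecutive on a trail, and one enters the cell while the other leaves it. Hence \eqref{balance} holds.

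\medskip
Call an intact run \emph{kept} if its arcs are kept. At each cell, match the kept entering arcs with the kept leaving arcs, so that the two arcs of each kept run are matched to each other. For each other matched pair choose a \emph{detour}: a path in the cell from the first vertex of the run of the entering arc to the last vertex of the run of the leaving arc. An unmarked cell has at most two detours. Following the matchings from $\sigma$ gives $m/2$ arc-disjoint directed trails from $\sigma$ to $\tau$. The kept runs and detours along one trail form a connected subset of $G$ that meets $A$ and $B$. Choose an $A$--$B$ path in each of these subsets, and let $\cP'$ be the resulting multiset.

For $v\in V(G)$, put $Y_\cP(v)=dm$ if some marked cell meets $N[v]$. Otherwise, let $Y_\cP(v)$ be the number of vertices of $N[v]$ in kept runs.

\sta{For every $v\in V(G)$, we have $0\le Y_\cP(v)\le2dm$,
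\[\ell_{\cP'}(v)\le Y_\cP(v)+8d^2\qquad\text{and}\qquad \mathbb E\,Y_\cP(v)\le\ell_\cP(v)/2+4d^2m/R.\]\label{load}}

Lemma~\ref{lem:basic}(a) gives $\ell_\cP(v)\le2dm$ and $\ell_{\cP'}(v)\le dm$. If no marked cell meets $N[v]$, then by \eqref{fewcells} at most $4d$ detours meet $N[v]$, each in at most $2d$ vertices. Since each run or detour is used by at most one of the $m/2$ trails, the bound on $\ell_{\cP'}(v)$ follows. Each vertex of $V_\cP$ is in a kept run with probability at most $1/2$, and by \eqref{fewcells} a marked cell meets $N[v]$ with probability at most $4d/R$. Hence \eqref{load} holds.

\medskip
For a cell $x$, consider the subgraph of $\Gamma$ induced by the band of $x$ and the two bands on each side of it, and let $\Omega(x)$ be its component containing $x$. The \emph{choices in $\Omega(x)$} are the variables $\rho_K$ with $K\subseteq\Omega(x)$, and the coins of the arcs of the cycles that belong to $\Omega(x)$.

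\sta{$Y_\cP(v)$ is determined by the choices in the sets $\Omega(x)$, where $x$ ranges over the cells meeting $N[v]$.\label{local}}

The choices in $\Omega(x)$ determine which cells of $\Omega(x)$ are marked. Suppose that $x$ is unmarked, and let $Q$ be its cluster. By \eqref{twobands}, $N_\Gamma[Q]\subseteq\Omega(x)$, so these choices determine $Q$. Let $E_Q$ be the set of arcs of the cycles in $Q$.

Consider an arc $e$ of a cycle $C\in Q$, and an end $y$ of $e$. If $y$ is not a neighbor of $C$ in $\Gamma$, then $y\in\{\sigma,\tau\}$ or $e$ is special at $y$. In this case $e$ is paired at $y$ with an arc of $C$, regardless of all marks. If $y$ is a neighbor of $C$ in $\Gamma$, then $y\in\Omega(x)$, so the choices in $\Omega(x)$ determine the partner of $e$ at $y$. This partner belongs to $C$ if $y$ is marked. If $y$ is unmarked, then $y\in Q$ and the partner is not special at $y$, so its cycle is adjacent to $y$ and belongs to $Q$.

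It follows that $E_Q$ is a union of closed trails, and that the choices in $\Omega(x)$ determine these trails and their directions. The arcs of the intact runs of $x$ are in $E_Q$. Hence \eqref{local} holds.

\medskip
We now consider all groups together. Call $v$ \emph{bad} if $\sum_\cP Y_\cP(v)$ exceeds its mean by at least $M^{0.9}$. The $g$ terms are independent, so by \eqref{load} and Hoeffding's inequality, $v$ is bad with probability at most
\[\exp\left(-\frac{2M^{1.8}}{g(2dm)^2}\right)\le\exp\left(-\frac{M^{0.3}}{4d^2}\right).\]
Let $x,x'$ be cells of the same group. If $\Omega(x)$ meets $\Omega(x')$, then $x'$ lies in the component of $x$ in the subgraph of $\Gamma$ induced by the band of $x$ and the six bands on each side of it. By \eqref{growth}, given $x$ there are at most $M^{143(R+1)}$ such cells $x'$. Each of them meets $N[v']$ for at most $2dMs$ vertices $v'$. By \eqref{fewcells} and \eqref{local}, the event that $v$ is bad is therefore mutually independent of all but at most
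\[g\cdot2d\cdot M^{143(R+1)}\cdot2dMs=\exp\bigl(O(M^{0.2}\ln M)\bigr)\]
of the other such events. By the Local Lemma there is an outcome with no bad vertex. Since $\sum_\cP\ell_\cP(v)=|N[v]|$, in this outcome the $M/2$ new paths have total load at most
\[\frac{|N[v]|}2+\frac{4d^2M}R+M^{0.9}+8d^2g\le\frac{\Lambda(G)}2+2M^{0.9}\]
at each vertex $v$. Now apply Lemma~\ref{lem:basic}(c).
\end{proof}

\begin{corollary}\label{cor:halving}
Let $M\ge M_0$ be a power of two. If no $A$--$B$ separator of $G$ has a core of size at most $3dM^{0.1}$, then $G$ has a blow-up $G'$ with $\kappa(G')\ge M$ and $\Lambda(G')\le60M^{0.9}$.
\end{corollary}
\begin{proof}
By Lemma~\ref{lem:lp}, for some $j$ there is a blow-up with $2^jM$ disjoint $A$--$B$ paths, in which the ratio of $\Lambda$ to this number of paths is at most $M^{-0.1}$. Apply Theorem~\ref{thm:halving} $j$ times. The step that starts with $2^iM$ paths adds at most $4(2^iM)^{-0.1}$ to the ratio. The final ratio is thus at most $M^{-0.1}\bigl(1+4\sum_{i\ge1}2^{-i/10}\bigr)<60M^{-0.1}$.
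\end{proof}

\section{Reducing the degree}\label{sec:degree}

\subsection{Taking a square root}

Our next aim is to replace the degree by roughly its square root, at little cost in the ratio $\kappa/\Lambda$. We use the iterated rounding method of Beck and Fiala~\cite{BF}. Whenever the rounding needs more freedom, we allow paths to switch at an additional clique.

\begin{theorem}\label{thm:root}
For every $\eps>0$ there is $M_1=M_1(d,\eps)$ as follows. Let $M\ge M_1$ be an integer and let $1\le L\le M$. If $\kappa(G)\ge M$ and $\Lambda(G)\le L$, then $G$ has an induced subgraph $G'$ with
\[\kappa(G')\ge M^{1-\eps}/\sqrt L\qquad\text{and}\qquad\Lambda(G')\le M^\eps\sqrt L.\]
\end{theorem}
\begin{proof}
We may assume that $G$ is $M$-minimal and $M$ is large. A \emph{block} is a component of one of the sets $U_0,U_1$ from Lemma~\ref{lem:minimal}. Blocks have at most $s=200d^2M^3$ vertices. Put
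\[r=6(d+2)\sqrt L\ln s,\quad q=\lceil M^{\eps/(2d)}\rceil,\quad\gamma=\lceil8d/\eps\rceil,\quad\lambda=(\gamma+1)q^d+6r,\quad\nu=\lfloor M/\sqrt L\rfloor.\]
Note that $\gamma$ does not depend on $M$, and that $(q/2)^\gamma\ge M^4/2^\gamma>s$.

\sta{There is a family $\cS$ of sets, each the intersection of a block with some $N[y]$, such that every vertex is in at most $r$ members of $\cS$, and for every block $K$ and $v\in K$, at most $d$ members of $\cS$ cover all but at most $\sqrt L$ vertices of $N[v]\cap K$.\label{cover}}

For a block $K$, form $Y\subseteq K$ by selecting each vertex independently with probability $\min(1,(d+2)\ln s/\sqrt L)$. For $v\in K$, Chernoff's bound shows that $|N[v]\cap Y|\ge r$ with probability at most $2^{-r}\le s^{-2}$. There are at most $s^{d+1}$ sets of the form $(N[v]\cap K)\sm N[I]$ with $v\in K$, $I\subseteq K$ and $|I|<d$. If such a set has at least $\sqrt L$ vertices, then it is disjoint from $Y$ with probability at most $s^{-d-2}$. So we can choose $Y$ for which none of these events occurs. Add the sets $N[y]\cap K$ with $y\in Y$ to $\cS$. Given $v\in K$, let $I$ be a maximal stable subset of $N[v]\cap Y$. Then $|I|<d$, and $(N[v]\cap K)\sm N[I]$ is disjoint from $Y$, so it has fewer than $\sqrt L$ vertices. Hence \eqref{cover} holds.

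\medskip
We maintain a digraph $H$, possibly with loops and parallel arcs, with a source $\sigma$, a sink $\tau$, and a $\sigma$--$\tau$ flow $f\colon E(H)\to[0,1]$ of value $\nu$. Every node other than $\sigma,\tau$ is labeled with a clique of $G$. Every arc $e$ carries a path $P_e$ of $G$. This path starts in the label of the tail of $e$ (in $A$ if the tail is $\sigma$), and ends in the label of the head of $e$ (in $B$ if the head is $\tau$). A \emph{copy} of a vertex $u$ is a pair $(u,e)$ with $u\in P_e$. Each copy has a \emph{rank}, and a copy of positive rank is \emph{owned} by a node.

Initially $H$ consists of $M$ arcs from $\sigma$ to $\tau$, carrying $M$ disjoint $A$--$B$ paths. Each arc has flow $\nu/M$, and each copy has rank $0$. An arc $e$, and each copy on it, is \emph{live} if $0<f(e)<1$. A node is \emph{busy} if it owns at least three live copies. A live copy is \emph{free} if it is not owned by a busy node.

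A \emph{split} is possible when there are $q$ free copies of the same rank $i$, whose vertices lie in one block and are pairwise equal or adjacent. To perform it, create a node $x$ labeled with the set of these vertices, and treat the $q$ copies in turn as follows. For a copy $(u,e)$, replace $e$ by two arcs, each with flow $f(e)$. The first goes from the tail of $e$ to $x$ and carries the part of $P_e$ ending at $u$. The second goes from $x$ to the head of $e$ and carries the part of $P_e$ starting at $u$. The copy $(u,e)$ is \emph{used up}, and the two new copies of $u$ have rank $i+1$ and are owned by $x$. All other copies on $e$ pass to the new arcs and retain their identity, rank and owner. Observe that the copies owned by a node always sit at distinct ends of arcs at that node.

The only other operation will be to change $f$ on live arcs. In particular, a copy that is not live never becomes live.

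\sta{No copy ever has rank greater than $\gamma$.\label{ranks}}

Fix a block, and let $n_i$ be the number of copies of rank $i$ in this block that have been used up by a given time. Then $n_0\le s$. The copies of rank $i+1$ in the block were created together with $n_i/q$ nodes. When a copy owned by one of these nodes is first chosen for a split, the node owns at most two live copies. So at most two of its copies are ever used up. Thus $n_{i+1}\le2n_i/q$, which gives $n_\gamma=0$. Hence \eqref{ranks} holds.

\medskip
Give a copy of rank $i$ the \emph{weight} $2^{-i}$. The copies of each vertex have total weight $1$, so by \eqref{ranks} there are at most $2^\gamma$ of them. In particular, only finitely many splits can occur. For $S\in\cS$, let $\phi(S)$ be the sum, over all copies $(u,e)$ with $u\in S$, of $f(e)$ times the weight of $(u,e)$. Initially $\phi(S)\le L\nu/M\le\sqrt L$, and splits do not change $\phi(S)$. We \emph{retire} $S$ permanently as soon as the vertices of $S$ have at most $\lambda$ live copies in total.

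\sta{If some arc is live and no split is possible, then there is a non-zero real circulation, supported on the live arcs, whose addition to $f$ preserves $\phi(S)$ for every unretired $S\in\cS$.\label{move}}

Let $a$ be the number of unretired sets, and let $b$ be the number of live copies owned by busy nodes. By Lemma~\ref{lem:basic}(b), each $S\in\cS$ has fewer than $q^d$ free copies of each rank. So every unretired set accounts for more than $6r$ of the $b$ copies. As every vertex is in at most $r$ sets, $a\le b/6$.

Let $H'$ consist of the live arcs and their ends, and let $\deg$ denote total degree in $H'$, with loops counted twice. Since $\nu$ is an integer, flow conservation implies that all degrees in $H'$ are at least two. The circulations on $H'$ form a vector space of dimension at least
\[|E(H')|-|V(H')|+1=1+\sum_{x\in V(H')}\frac{\deg(x)-2}2\ge1+\sum_{x\text{ busy}}\frac{\deg(x)}6\ge1+\frac b6>a.\]
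Each unretired set imposes one homogeneous linear condition. Hence \eqref{move} holds.

\medskip
Perform a split whenever one is possible. Otherwise, if some arc is live, add to $f$ a multiple of the circulation from \eqref{move}, chosen so that $f$ stays in $[0,1]$ and at least one arc ceases to be live. The process ends with an integral flow, and with all sets retired. At the time when $S$ was retired, $\phi(S)\le\sqrt L$ and the live copies in $S$ had total weight at most $\lambda$. Therefore $\phi(S)\le\sqrt L+\lambda$ at the end.

Let $G'$ be induced by the union of the paths $P_e$ with $f(e)=1$. These arcs include $\nu$ arc-disjoint directed trails from $\sigma$ to $\tau$. Each trail gives a connected subset of $G'$ that meets $A$ and $B$, and every vertex is in at most $2^\gamma$ of these subsets. By Menger's theorem, $\kappa(G')\ge\nu/2^\gamma\ge M^{1-\eps}/\sqrt L$.

By \eqref{ranks}, $|G'\cap S|\le2^\gamma(\sqrt L+\lambda)$ for all $S\in\cS$. By \eqref{cover}, for every block $K$ the graph $G'\cap K$ has closed neighborhoods of size at most $D=d2^\gamma(\sqrt L+\lambda)+\sqrt L$, and so it has chromatic number at most $D$. Blocks in the same set $U_i$ are anticomplete, so $G'$ has chromatic number at most $2D$. Lemma~\ref{lem:basic}(a) now gives
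\[\Lambda(G')\le2dD=O_{d,\eps}\bigl(M^{\eps/2}+\sqrt L\ln M\bigr),\]
which is at most $M^\eps\sqrt L$ for large $M$.
\end{proof}

\subsection{Reaching bounded degree}

Once the degree is a very small power of $\kappa$, we can afford a polynomial loss. The idea of contracting small connected sets and then discarding unused vertices comes from~\cite{GKL,HNST,Korhonen}.

\begin{lemma}\label{lem:bounded}
There are constants $C=C(d)$ and $D=D(d)$ such that, if $G$ is non-empty, then it has an induced subgraph $G'$ with $\Lambda(G')\le D$ and $\kappa(G')\ge\kappa(G)/\Lambda(G)^C$.
\end{lemma}
\begin{proof}
Let $r=8d$, $q=2r^2$, $D=4d(r^2q^d+1)$ and $C=r\log_2q$. Suppose that $L=\Lambda(G)>D$. It suffices to find $X\subseteq V(G)$ with $\Lambda(X)\le L/2$ and $\kappa(X)\ge\kappa(G)/q^r$, since this step needs to be applied at most $\log_2L$ times.

Take a maximal sequence $S_1,S_2,\dots$ of non-empty sets, each included in the closed neighborhood of a vertex, with the following property: every $u\in S_i$ has at least $L/r$ neighbors $u'\in S_i$ such that no earlier set contains both $u$ and $u'$. Each vertex is in at most $r$ of the sets. Let each vertex assign distinct labels from $\{1,\dots,r\}$ to the sets containing it. For every $i$ and $j$, use Lemma~\ref{lem:basic}(b) to partition the vertices that assign label $j$ to $S_i$ into cliques of size $q$, called \emph{$j$-cliques}, and fewer than $q^d$ other vertices. For fixed $j$, the $j$-cliques are pairwise disjoint.

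For $j=1,\dots,r$ in turn, do the following in the current graph. Contract what remains of each $j$-clique, putting the new vertex in $A$ (or $B$) if the contracted set meets $A$ (or $B$). By Menger's theorem this decreases $\kappa$ by a factor of at most $q$. Take a maximum family of disjoint $A$--$B$ paths in the contracted graph, and lift it to disjoint $A$--$B$ paths that together use at most two vertices of each $j$-clique. Delete all vertices not on these paths.

Let $X$ be the set that remains. Then $\kappa(X)\ge\kappa(G)/q^r$, and $|X\cap S_i|\le2L/q+rq^d$ for every $i$. Call an edge \emph{covered} if some $S_i$ contains both its ends. Each vertex is incident with at most $r(2L/q+rq^d)=L/r+r^2q^d$ covered edges of $X$. By the maximality of the sequence, every non-empty $Z\subseteq N[v]\cap X$ has a vertex incident with fewer than $L/r$ uncovered edges of $Z$. So greedy coloring shows that $N[v]\cap X$ has chromatic number at most $2L/r+r^2q^d+1$. By Lemma~\ref{lem:basic}(a), $|N[v]\cap X|\le L/4+D/4\le L/2$.
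\end{proof}

The last ingredient is the case of bounded degree.

\begin{theorem}[\cite{GKL,HNST}]\label{thm:bddeg}
For every $D$ there is $\beta$ such that, for all $k$, a graph of maximum degree at most $D$ with at least $\beta k$ disjoint $A$--$B$ paths has $k$ pairwise anticomplete $A$--$B$ paths.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:menger}]
Take $C,D$ from Lemma~\ref{lem:bounded} and $\beta$ from Theorem~\ref{thm:bddeg}. Choose $\delta\in(0,0.01)$ with $(0.1-2\delta)(1+\eps)\ge0.1$, then a positive integer $j$ with $C2^{-j}\le\delta/2$, and then $\eta>0$ with $2(j+C)\eta\le\delta/2$. Let $M$ be the least power of two that is at least $k^{10(1+\eps)}$ and at least a sufficiently large constant depending on $d$ and $\eps$. Then $3dM^{0.1}=O_{d,\eps}(k^{1+\eps})$, so we may assume that no $A$--$B$ separator has a core of size at most $3dM^{0.1}$.

Define
\[L_0=60M^{0.9},\qquad L_{i+1}=M^\eta\sqrt{L_i},\qquad K_i=L_iM^{0.1-2i\eta}/60.\]
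Then $K_0=M$ and $K_{i+1}=K_iM^{-\eta}/\sqrt{L_i}$. For $i\le j$ we have $L_i\ge1$ and $L_iM^{0.09}/60\le K_i\le M$. In particular, $K_i\ge\max(L_i,M_1(d,\eta))$.

We construct blow-ups $G_0,\dots,G_j$ of $G$ with $\kappa(G_i)\ge K_i$ and $\Lambda(G_i)\le L_i$. Corollary~\ref{cor:halving} gives $G_0$. Theorem~\ref{thm:root}, applied to $G_i$ with $\eta,\lceil K_i\rceil,L_i$ in place of $\eps,M,L$, gives $G_{i+1}$.

Since $L_0\le M$, we have $L_j\le M^{2\eta+2^{-j}}$. By Lemma~\ref{lem:bounded}, $G_j$ has an induced subgraph $G'$ with $\Lambda(G')\le D$ and
\[\kappa(G')\ge K_j/L_j^C\ge M^{0.1-\delta}/60\ge\beta M^{0.1-2\delta}\ge\beta k.\]
By Theorem~\ref{thm:bddeg}, $G'$ has $k$ pairwise anticomplete $A$--$B$ paths. As $G'$ is a blow-up of $G$, so does $G$.
\end{proof}

\section{From stars to subdivided stars}\label{sec:stars}

From now on $G$ is no longer assumed to be $K_{1,d}$-free. In this section we prove:

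\begin{theorem}\label{thm:mengerF}
For all positive integers $t,k$ there is $c=c(t,k)$ as follows. If $G$ is $\{F_t,K_{t,t}\}$-free and $A,B\subseteq V(G)$, then $G$ has either $k$ pairwise anticomplete $A$--$B$ paths, or an $A$--$B$ separator $X$ with $\alpha(X)\le c$.
\end{theorem}

We first treat sets of bounded size in place of paths. Theorem~5.1 of~\cite{TI5} concerns $K_{t,t}$-free graphs that do not contain the $2$-subdivision of a fixed complete graph. The $2$-subdivision of a large complete graph contains $F_t$, so it has the following special case.

\begin{theorem}[\cite{TI5}]\label{thm:heavy}
For all positive integers $t$ and $C\ge2$ there is $c_0$ as follows. Let $G$ be $\{F_t,K_{t,t}\}$-free, let $Y\subseteq V(G)$, and let $Z$ be the set of vertices $z$ with $\alpha(N(z)\cap Y)\ge\alpha(Y)/C$. Then $\min(\alpha(Y),\alpha(Z))\le c_0$.
\end{theorem}

The next lemma is due to Hajebi and Spirkl~\cite[Theorem~5.1]{HS}, who proved it without excluding $F_t$, as a tool for hitting families of small sets. We include a short derivation of the case we need.

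\begin{lemma}\label{lem:many}
For all positive integers $t,r,k$ there is $c(t,r,k)$ as follows. Let $G_1,\dots,G_r$ be $\{F_t,K_{t,t}\}$-free graphs on the same vertex set $V$, with no common stable set of size $k$. Then $V=X_1\cup\dots\cup X_r$, where $\sum_i\alpha(G_i[X_i])\le c(t,r,k)$.
\end{lemma}
\begin{proof}
For $W\subseteq V$, let $\mu(W)$ be the minimum of $\sum_i\alpha(G_i[X_i])$ over all covers $(X_1,\dots,X_r)$ of $W$. This function is monotone and subadditive. We bound $\mu(V)$ by induction on $r$ and then on $k$; the cases $r=1$ and $k=1$ are trivial.

Take an optimal cover of $V$. By symmetry we may assume that $a=\alpha(G_r[X_r])$ is the largest term. Then $\mu(V)\le ra$, and $\mu(X_r)=a$ by optimality. Let $p=rt$, and apply Theorem~\ref{thm:heavy} to $G_r$ with $Y=X_r$ and $C=2p$. We are done if $a\le c_0$, so assume that $\mu(Z)\le c_0$. By induction on $r$, we may also assume that some $S\subseteq V\sm Z$ of size $p$ is stable in each of $G_1,\dots,G_{r-1}$. By the pigeonhole principle, $X_r$ is covered by the following sets:
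\begin{itemize}
\item $X_r\cap N_{G_r}[S]$, for which $\mu\le a/2+p$;
\item for each $v\in S$, the set of vertices other than $v$ that are adjacent to $v$ in none of the graphs, for which $\mu\le c(t,r,k-1)$;
\item for each $i<r$ and each $t$-subset of $S$, the set of its common neighbors in $G_i$, for which $\mu<t$.
\end{itemize}
Therefore $a\le a/2+p+p\,c(t,r,k-1)+r2^pt$, and this bounds $a$.
\end{proof}

\begin{corollary}\label{cor:hitting}
For all positive integers $t\ge2$, $r$ and $k$ there is $c$ as follows. Let $G$ be $\{F_t,K_{t,t}\}$-free, and let $\cE$ be a family of non-empty subsets of $V(G)$, each of size at most $r$. Then either $\cE$ has $k$ pairwise anticomplete members, or some $X\subseteq\bigcup\cE$ with $\alpha(X)\le c$ meets every member of $\cE$.
\end{corollary}
\begin{proof}
List each $E\in\cE$ as $E(1),\dots,E(r)$, with repetitions if necessary. Let $G_i$ be the graph on $\cE$ in which distinct $E,E'$ are adjacent when $E(i)$ and $E'(i)$ are equal or adjacent. It is a blow-up of $G$. No two vertices of $F_t$ or of $K_{t,t}$ have the same closed neighborhood, so $G_i$ is $\{F_t,K_{t,t}\}$-free.

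Apply Lemma~\ref{lem:many} with a large integer $k'=k'(t,r,k)$ in place of $k$. If we obtain sets $X_1,\dots,X_r$, then $X=\bigcup_i\{E(i):E\in X_i\}$ is as required. Otherwise there is a common stable set $\{E_1,\dots,E_{k'}\}$. Color a pair $a<b$ with $0$ if $E_a$ and $E_b$ are anticomplete, and otherwise with some $(i,j)$ such that $E_a(i)$ and $E_b(j)$ are equal or adjacent. Ramsey's theorem gives a monochromatic set of $\max(k,2t)$ indices, which we may assume to be the first ones. If its color is $(i,j)$, then $\{E_a(i):a\le t\}$ and $\{E_b(j):t<b\le2t\}$ are stable sets of size $t$, and each vertex of one is equal or adjacent to each vertex of the other. As $t\ge2$, they are disjoint and form a $K_{t,t}$, a contradiction. So the color is $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mengerF}]
We may assume that $t\ge2$, and that $G$ does not have $k$ pairwise anticomplete $A$--$B$ paths. Since $G$ is $F_t$-free, it does not have $t$ pairwise anticomplete induced copies of $\Sigma_t$ either. By Corollary~\ref{cor:hitting}, a set of bounded stability number meets all induced copies of $\Sigma_t$ and all $A$--$B$ paths with at most $2t$ vertices. We put this set in the separator and delete it. So we may assume that $G$ is $\Sigma_t$-free and that every $A$--$B$ path has more than $2t$ vertices.

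\sta{There is $b=b(t)\ge1$ such that every vertex $v$ belongs to a set $R_v$ with $\alpha(N(R_v))\le b$ that does not meet both $A$ and $B$.\label{regions}}

A \emph{leg} is a set $P\sm\{v\}$, where $P$ is a path with $t$ edges and with an end at $v$. No $t$ legs are pairwise anticomplete, because $G$ is $\Sigma_t$-free. By Corollary~\ref{cor:hitting}, some set $Z_v$ of bounded stability number meets all legs and does not contain $v$. Let $R_v$ be the component of $G\sm Z_v$ containing $v$. Then $N(R_v)\subseteq Z_v$. Since $R_v$ includes no leg, all its vertices are at distance less than $t$ from $v$ in $R_v$. So $R_v$ cannot meet both $A$ and $B$. Hence \eqref{regions} holds.

\medskip
Call the sets $R_v$ \emph{regions}. A \emph{piece} is a connected set that is included in the union of two regions, but not in any single region. For each piece $Q$, fix two regions $R,R'$ that cover it, and put $Z(Q)=N(R)\cup N(R')$. Thus $\alpha(Z(Q))\le2b$.

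\sta{Every piece that touches a piece $Q$ meets $Z(Q)$.\label{pieces}}

Such a piece touches $R$ or $R'$, say $R$. It is connected and is not included in $R$, so it meets $N(R)$. Hence \eqref{pieces} holds.

\medskip
Let $G^*$ be the graph whose vertices are the pieces, two being adjacent when they touch. By \eqref{pieces}, $G^*$ is $K_{1,2b+1}$-free. Let $A^*$ and $B^*$ be the sets of pieces that meet $A$ and $B$, respectively. Pairwise anticomplete $A^*$--$B^*$ paths of $G^*$ yield, by taking unions of pieces, pairwise anticomplete connected subsets of $G$ that meet $A$ and $B$. So there are fewer than $k$ of them. By Theorem~\ref{thm:menger}, there is a set $\mathcal Y$ of pieces, of size bounded in terms of $t$ and $k$, such that $N_{G^*}[\mathcal Y]$ is an $A^*$--$B^*$ separator. Let $X=\bigcup_{Q\in\mathcal Y}Z(Q)$. Then $\alpha(X)\le2b|\mathcal Y|$.

It remains to check that $X$ meets every $A$--$B$ path $P$. For $v\in P$, take a maximal subpath of $P$ that contains $v$ and is included in some region. By \eqref{regions} it is not all of $P$, and extending it by one vertex of $P$ gives a piece. Thus $P$ is the union of the pieces that it includes. These pieces form a connected subset of $G^*$ that meets $A^*$ and $B^*$, so one of them touches a member of $\mathcal Y$. By \eqref{pieces}, it meets $X$.
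\end{proof}

\section{Completing the proof}\label{sec:final}

A \emph{weight function} on $G$ is a map $w\colon V(G)\to[0,1]$ of total weight at most $1$. A set $X$ is a \emph{$w$-balanced separator} if each component of $G\sm X$ has weight at most $1/2$. We need two known facts. The first is a special case of Lemma~7.1 of~\cite{TI2}. The second is the Gy\'arf\'as path argument; see Lemma~5.3 of~\cite{CPPT}.

\begin{lemma}[\cite{TI2}]\label{lem:septotree}
Let $K$ be a positive integer. If $G$ has a $w$-balanced separator $X$ with $\alpha(X)\le K$ for every weight function $w$, then its tree independence number is at most $5K$.
\end{lemma}

\begin{lemma}[\cite{CPPT}]\label{lem:gyarfas}
For every weight function $w$ on a connected graph, there is a path $P$ such that $N[P]$ is a $w$-balanced separator.
\end{lemma}

The argument below adapts the construction of grid-like minors by Reed and Wood~\cite{RW}, with Theorem~\ref{thm:mengerF} in place of Menger's theorem.

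\begin{proof}[Proof of Theorem~\ref{thm:main}]
The class in the theorem grows with $t$, so we may assume that $t\ge5$. Let $G$ be $\cW_t\cup\cL_t\cup\{F_t,K_{t,t}\}$-free. By Theorem~\ref{thm:clean} there is a positive integer $h=h(t)$ such that every $4$-colorable induced subgraph of $G$ has treewidth less than $h$. Put $p=2h+1$ and $m=4hp^4$. Let $k=c(t,m)$ be an integer as in Theorem~\ref{thm:mengerF}, and put $K=p+2kp$.

For two families $\cP,\mathcal Q$ of paths, let $J(\cP,\mathcal Q)$ be the bipartite graph on their disjoint union in which $P\in\cP$ is adjacent to $Q\in\mathcal Q$ when they touch.

\sta{If each of $\cP,\mathcal Q$ consists of pairwise anticomplete paths, then $J(\cP,\mathcal Q)$ has treewidth less than $2h$.\label{touching}}

The union of all these paths induces a $4$-colorable graph, so it has a tree decomposition with bags of size at most $h$. In each bag, replace every vertex by the at most two paths that contain it. The result is a tree decomposition of $J(\cP,\mathcal Q)$. Hence \eqref{touching} holds.

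\medskip
We show that $G$ has tree independence number at most $5K$. Suppose not. By Lemma~\ref{lem:septotree} there is a weight function $w$ such that, whenever $\alpha(X)\le K$, the graph $G\sm X$ has a component $D(X)$ of weight more than $1/2$. This component is unique, and $D(X')\subseteq D(X)$ when $X\subseteq X'$. Call a set $Y$ \emph{small} if $Y\cap D(X)=\emptyset$ for some $X$ with $\alpha(X)\le k$; such a set $X$ is a \emph{witness} for $Y$. Otherwise $Y$ is \emph{large}.

\sta{There are pairwise anticomplete paths $T_1,\dots,T_p$ such that each $N[T_i]$ is large.\label{branch}}

Let $X_0$ be the set of vertices $v$ for which $N[v]$ is large. If $\alpha(X_0)\ge p$, then we can use one-vertex paths, so assume that $\alpha(X_0)<p$. For $i=1,\dots,p$, we find a path $T_i\subseteq D(X_{i-1})$ with $N[T_i]$ large, and a set $X_i\supseteq X_{i-1}$ with $\alpha(X_i)\le p+2ki$ and $N[T_i]\cap D(X_i)=\emptyset$. These paths are then pairwise anticomplete.

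Given $X_{i-1}$, apply Lemma~\ref{lem:gyarfas} to $D(X_{i-1})$ to get a path $P$. If $N[P]$ had a witness $X$, then $D(X_{i-1}\cup X)$ would be a connected subset of $D(X_{i-1})\sm N[P]$ of weight more than $1/2$, which is impossible. So there is a minimal subpath $T_i$ of $P$ with $N[T_i]$ large. It is disjoint from $X_0$, and therefore has at least two vertices. By minimality, $N[T_i]$ is the union of two small sets. Let $X_i$ be the union of $X_{i-1}$ and their two witnesses. Hence \eqref{branch} holds.

\medskip
Let $i<j$. If $\alpha(X)\le k$, then $D(X)$ meets both $N[T_i]$ and $N[T_j]$, so $X$ does not separate these sets. By Theorem~\ref{thm:mengerF}, there is a family $\cP_{ij}$ of $m$ pairwise anticomplete $N[T_i]$--$N[T_j]$ paths.

Choose $P_{ij}\in\cP_{ij}$ uniformly and independently for all $i<j$. For two different pairs, $J(\cP_{ij},\cP_{i'j'})$ has $2m$ vertices, and so by \eqref{touching} it has at most $4hm$ edges. Thus $P_{ij}$ touches $P_{i'j'}$ with probability at most $4h/m=p^{-4}$. There are fewer than $p^4$ such events, so for some choice the paths $P_{ij}$ are pairwise anticomplete.

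Each $P_{ij}$ touches $T_i$ and $T_j$. Consequently $J(\{T_1,\dots,T_p\},\{P_{ij}:i<j\})$ has a subdivision of $K_p$ as a subgraph, and its treewidth is at least $p-1=2h$. This contradicts \eqref{touching}.
\end{proof}

\end{document}
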